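\documentclass[11pt]{amsart}

\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{hyperref}
\usepackage{enumitem}
\usepackage[top=3.5cm, bottom=3.5cm, left=2.5cm, right=2.5cm]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newtheorem*{remarks*}{Remarks}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bG}{\overline{\Gamma}}
\newcommand{\tG}{\widetilde{\Gamma}}

\numberwithin{equation}{section}

\title{A local structure theorem for graphs of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The theorems of Gromov and Trofimov, and their finitary versions, describe graphs of polynomial growth that have a transitive group of automorphisms. We show that no automorphisms need be assumed: it is enough to count isomorphism types of balls. Suppose that in a connected, locally finite graph every ball of radius $2n$ is covered by $K$ balls of radius $n$, and that there are at most $n/C$ types of ball of radius $Cn$, where $C$ depends only on $K$. We prove that, after collapsing blocks of diameter at most $70n$, the graph is a quotient of a graph carrying a proper cocompact action of a virtually nilpotent group, with bounds depending only on $K$. It follows that the graph is uniformly doubling at every larger scale. We also deduce that a graph of polynomial growth with $o(r)$ types of ball of radius $r$ is quasi-isometric to a nilpotent group. This is false with $O(r)$ in place of $o(r)$.
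\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Gromov \cite{gromov} proved that a finitely generated group of polynomial growth is virtually nilpotent, and Trofimov \cite{trof} extended this to vertex-transitive graphs. In both theorems the growth hypothesis can be made local. Breuillard, Green and Tao \cite{bgt} showed that for groups it suffices to control the growth at one large scale, and Tessera and Tointon did the same for vertex-transitive graphs. To state their result, call a map between metric spaces a \emph{$(1,L)$-quasi-isometry} if it changes each distance by at most $L$ and its image comes within $L$ of every point.

\begin{theorem}[Tessera--Tointon {\cite[Theorem 1.3]{tt}}]\label{thm:tt}
Let $\Gamma$ be a connected, locally finite vertex-transitive graph whose balls satisfy $|B(x,3n)|\le K|B(x,n)|$ for one $n$ that is large enough in terms of $K$. Then there is a $(1,O_K(n))$-quasi-isometry from $\Gamma$ to a locally finite Cayley graph of a group having a nilpotent normal subgroup of rank, step and index $O_K(1)$.
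\end{theorem}

The other hypothesis, vertex transitivity, is still global. It cannot be checked by looking at balls of a given radius, and it is where the proof begins, since the approximate groups that drive the argument are subsets of $\Aut(\Gamma)$. In this paper we make this hypothesis local as well, and weaken it to a counting condition. The resulting theorem does not assume that $\Gamma$ has a single non-trivial automorphism, so the nilpotent group has to be constructed.

Given a graph $\Gamma$, the \emph{$r$-type} of a vertex $x$ is the isomorphism class of the subgraph induced on $B(x,r)$, rooted at $x$. We write $p_\Gamma(r)$ for the number of $r$-types occurring in $\Gamma$. This is a non-decreasing function of $r$, identically $1$ if $\Gamma$ is vertex transitive. We say that $\Gamma$ is \emph{$K$-doubling at scale $n$} if every ball of radius $2n$ is covered by $K$ balls of radius $n$.

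\begin{theorem}[main result, simple form]\label{thm:simple}
For every $K\ge1$ there exists $C\in\N$ with the following property. Let $\Gamma$ be a connected, locally finite graph that is $K$-doubling at some scale $n\in\N$ for which
\[
p_\Gamma(Cn)\le n/C.
\]
Then there is a connected, locally finite graph $\Delta$, and there are groups $\Lambda<G<\Aut(\Delta)$, such that $\Gamma$ is $(1,70n)$-quasi-isometric to $\Delta/\Lambda$. The group $G$ has finite vertex stabilisers, at most $p_\Gamma(Cn)$ orbits, and a nilpotent normal subgroup of rank, step and index $O_K(1)$.
\end{theorem}

None of the constants depends on the degrees of $\Gamma$. A fuller statement is given in Theorem \ref{thm:main}.

We give three applications. The first two say that, in a graph with few types of ball, information about the growth at one scale propagates to all larger scales. For Cayley graphs, results of this kind are due respectively to Breuillard and Tointon \cite[Theorem 1.1]{bt} and to Breuillard, Green and Tao \cite[Corollary 11.9]{bgt}.

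\begin{corollary}\label{cor:doubling}
A graph satisfying the hypotheses of Theorem \ref{thm:simple} is $O_K(1)$-doubling at every scale $r\ge n$.
\end{corollary}

\begin{corollary}\label{cor:one.ball}
Given $d>0$ and $\eps\in(0,1)$ there exists $r_0$ with the following property. Let $\Gamma$ be a connected, locally finite graph, and suppose that
\[
|B(e,r)|\le r^d\qquad\text{and}\qquad p_\Gamma(r)\le r^{1-\eps}
\]
for some vertex $e$ and some integer $r\ge r_0$. Then $|B(x,m)|\le m^{O_{d,\eps}(1)}$ for every vertex $x$ and every $m\ge r$. Moreover, the conclusion of Theorem \ref{thm:simple} holds with $K=O_{d,\eps}(1)$ and some $n\le r^{1-\eps/3}$.
\end{corollary}

For a finite graph with $r\ge|\Gamma|^{1/d}$ the first hypothesis is automatic. Thus, for example, Corollary \ref{cor:one.ball} describes every large finite connected graph in which the balls of radius $\lceil|\Gamma|^{1/100}\rceil$ are all isomorphic.

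The third application is a version of the Gromov--Trofimov theorem for arbitrary graphs. It is modelled on the theorem of Morse and Hedlund \cite{mh} that a bi-infinite word with at most $r$ distinct subwords of length $r$ is periodic.

\begin{corollary}\label{cor:mh}
Let $\Gamma$ be a connected, locally finite graph with $p_\Gamma(r)=o(r)$. Suppose that there are a vertex $e$ and a number $d$ such that $|B(e,r)|\le r^d$ for infinitely many $r\in\N$. Then $\Gamma$ has a partition into blocks of bounded diameter such that a finitely generated virtually nilpotent group acts on the quotient graph with finite stabilisers and finitely many orbits. In particular, $\Gamma$ is quasi-isometric to a finitely generated nilpotent group, and $|B(e,r)|\asymp r^D$ for some integer $D$.
\end{corollary}

The threshold here is the right one: for every real $D>1$ there is a tree with $p_\Gamma(r)=O(r)$ and $|B(e,r)|\asymp r^D$. See Section \ref{sec:detail}.

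Several earlier theorems obtain global symmetry from local data. For point sets in Euclidean space there is the local criterion of Delone, Dolbilin, Shtogrin and Galiulin \cite{ddsg}, and the theorem of Lagarias and Pleasants \cite{lp} that a Delone set with sublinearly many patches is a crystal. For graphs, Benjamini and Ellis \cite{be} described those that are locally isomorphic to $\mathbb{Z}^d$. De la Salle and Tessera \cite{st} showed that many Cayley graphs, including those of torsion-free virtually nilpotent groups, cover every graph with the same large balls. In all of these results a homogeneous model is given in advance, and the radius is allowed to depend on it. In Theorem \ref{thm:simple} the model is part of the conclusion.

The main difficulty is that isomorphisms between balls do not form a group, or even a local group. Composing two of them shrinks the domain, and one of them may be the identity on a large ball without being the identity further out. Carolino's theorem on locally compact approximate groups \cite{ca}, on which the proof of Theorem \ref{thm:tt} rests, is therefore not available. We attach to each vertex $x$ a family $W_x$ of functions, and record an isomorphism of balls only through its action on $W_x$. We prove that these actions satisfy unique continuation and have stabilisers of bounded order. They can then be continued along paths and assembled into a discrete group, to which \cite{bgt} applies.

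The construction of $W_x$ and the estimates in Proposition \ref{prop:gleason} adapt an idea of Jing and Tran, which they sketch for approximate groups in the announcement \cite{jt}. They choose a vector that is a multiple of a weighted average of nearby bump functions, and read off a Gleason metric from the top eigenspaces of an associated positive operator. We use none of their results, and give full proofs of what we need. Lemma \ref{lem:singer} is a version of the stabilisation argument of Singer \cite{singer} and of \cite{ddsg}.

\begin{remark*}
This paper removes the symmetry hypothesis from the theory, but does not weaken the growth hypothesis. In particular it makes no progress on Grigorchuk's gap conjecture. We also do not decide whether the graph $\Gamma$ in Corollary \ref{cor:mh} itself has finitely many orbits. Our arguments are effective apart from the two quoted results, Theorems \ref{thm:bgt} and \ref{thm:bt}. Effective versions of the main theorem of \cite{bgt} appear in \cite{gupta} and are announced in \cite{jt}, but we do not track constants.
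\end{remark*}

\subsection*{Notation}
The expressions $X\ll Y$, $Y\gg X$ and $X=O(Y)$ mean that $|X|$ is at most a constant times $Y$, and $X\asymp Y$ means $X\ll Y\ll X$. Subscripts list parameters on which the constant may depend. In Sections \ref{sec:centres}--\ref{sec:proof} implied constants may always depend on $K$, but never on $\Gamma$, $n$ or $C$. We write $t_+=\max(t,0)$. The notation $\Lambda<G$ for a subgroup allows $\Lambda=G$.

\section{Detailed statement of the main result}\label{sec:detail}

Graphs are undirected and have no loops or multiple edges. We identify a graph with its vertex set, and write $d(x,y)$ for the graph metric. If $\sigma$ is a partition of $\Gamma$, the quotient graph $\Gamma/\sigma$ has the blocks of $\sigma$ as its vertices, two distinct blocks being adjacent if some edge of $\Gamma$ joins them. For $\Lambda<\Aut(\Delta)$ we write $\Delta/\Lambda$ for the quotient by the partition into orbits. The \emph{rank} of a nilpotent group is the least size of a generating set.

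\begin{theorem}[main result, detailed form]\label{thm:main}
For every $K\ge1$ there exists $C\in\N$ with the following property. Let $\Gamma$ be a connected, locally finite graph that is $K$-doubling at scale $n\in\N$, and suppose that $p_\Gamma(Cn)\le n/C$. Then there exist a partition $\sigma$ of $\Gamma$, a connected, locally finite graph $\Delta$, and groups $\Lambda<G<\Aut(\Delta)$ such that
\begin{enumerate}[label=(\roman*)]
\item\label{m:diam} every block of $\sigma$ has diameter at most $70n$;
\item\label{m:qi} the projection $\Gamma\to\Gamma/\sigma$ is a $(1,70n)$-quasi-isometry;
\item\label{m:iso} $\Gamma/\sigma$ is isomorphic to $\Delta/\Lambda$;
\item\label{m:nilp} $G$ has a nilpotent normal subgroup of rank, step and index $O_K(1)$;
\item\label{m:orbits} $G$ has at most $p_\Gamma(Cn)$ orbits on $\Delta$, and its vertex stabilisers have order $O_K(1)$; and
\item\label{m:normal} the normaliser of $\Lambda$ in $G$ has finite index if $r-p_\Gamma(r)$ is unbounded above, and is transitive on $\Delta$ if $\Gamma$ is vertex transitive.
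\end{enumerate}
\end{theorem}

\begin{remarks*}\mbox{}
\begin{enumerate}[label=(\arabic*)]
\item A graph as in Theorem \ref{thm:tt} is $K^3$-doubling at scale $2n$, by \cite[Proposition 6.1]{tt}. Conclusion \ref{m:normal} then gives a transitive action of a subquotient of $G$ on $\Gamma/\sigma$ with finite stabilisers, so Theorem \ref{thm:tt} is a special case of Theorem \ref{thm:main}.

\item The subgroup $\Lambda$ cannot be dispensed with. Take the quotient of the square grid by a glide reflection of length $10Cn$. All of its balls of radius $Cn$ are isomorphic to those of the grid, but it is quasi-isometric to a ray, and hence not to any finitely generated group.

\item The bound $n/C$ cannot be replaced by $n$. Subdivide every edge of the $3$-regular tree into $n$ edges. The resulting graph is $O(1)$-doubling at scale $n$ and has $p_\Gamma(r)\le n$ for every $r$, but it grows exponentially.

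\item In Corollary \ref{cor:mh} one cannot replace $o(r)$ by $O(r)$. Fix $a>1$, and let $\Gamma$ be the rooted tree in which a vertex has two children if its depth has the form $\lfloor a^k\rfloor$, and one child otherwise. Balls about the root have size $\asymp r^{1+\log_a2}$. The $r$-type of a vertex depends only on its depth, and beyond depth $O_a(r)$ a ball of radius $r$ meets at most one branching level. Hence $p_\Gamma(r)=O_a(r)$.
\end{enumerate}
\end{remarks*}

We use two results on groups. Recall that a \emph{$K$-approximate group} is a symmetric subset $A$ of a group, containing the identity, such that $A^2$ is covered by $K$ left translates of $A$.

\begin{theorem}[Breuillard--Green--Tao {\cite[Corollary 11.2 and Remark 11.4]{bgt}}, as stated in {\cite[Theorem 6.4]{tt}}]\label{thm:bgt}
Let $S$ be a finite symmetric generating set of a group $G$, with $1\in S$. Suppose that $S^m$ is a $K$-approximate group, where $m$ is large enough in terms of $K$. Then $G$ has normal subgroups $H<G_1$ such that $H\subset S^{4m}$, the index of $G_1$ is $O_K(1)$, and $G_1/H$ is nilpotent of rank and step $O_K(1)$.
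\end{theorem}

\begin{theorem}[Breuillard--Tointon {\cite[Theorem 1.1]{bt}}]\label{thm:bt}
Let $S$ be a finite symmetric subset of a group, with $1\in S$. Suppose that $|S^{2m+1}|\le K|S^m|$, where $m$ is large enough in terms of $K$. Then $|S^{cj}|\ll_{K,c}|S^j|$ for all $j\ge m$ and $c\in\N$.
\end{theorem}

\section{Local symmetries}

Let $\Gamma$ be a connected, locally finite graph. A \emph{local symmetry of radius $r$ at $x$} is a map $g$, defined at least on $B(x,r)$, that restricts to an isomorphism of rooted graphs $B(x,r)\to B(gx,r)$. Thus $x$ and $y$ have the same $r$-type if and only if some local symmetry of radius $r$ at $x$ sends $x$ to $y$. A local symmetry of radius $r$ also has every smaller radius.

If $g$ has radius $r$ at $x$ then $g^{-1}$ has radius $r$ at $gx$. Moreover, $g$ has radius $r-d(x,y)$ at each $y\in B(x,r)$, because paths of that length starting at $y$ stay in $B(x,r)$, and likewise for $gy$.

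The next lemma says that the radius lost in a product depends on how far the base point travels, and not on the number of factors.

\begin{lemma}\label{lem:product}
Let $g_1,\ldots,g_k$ be local symmetries of radius $r$ at $x$, let $s\le r$, and suppose that $g_i\cdots g_1x\in B(x,s)$ for every $i$. Then $g_k\cdots g_1$ has radius $r-s$ at $x$.
\end{lemma}
\begin{proof}
Each $g_{i+1}$ has radius $r-s$ at $g_i\cdots g_1x$.
\end{proof}

A bound on the number of types forces local symmetries to be plentiful.

\begin{lemma}\label{lem:dense}
Suppose that $p=p_\Gamma(r)\le r$. Then for all $x,z\in\Gamma$ there is a local symmetry $g$ of radius $r-p$ at $x$ with $d(gx,z)<p$.
\end{lemma}
\begin{proof}
Let $X$ be the set of vertices with the same $(r-p)$-type as $x$. The number $\min(d(y,X),p)$ is determined by the $r$-type of $y$. If $d(z,X)\ge p$ then this number takes all of the values $0,1,\ldots,p$ on a shortest path from $X$ to $z$, giving $p+1$ distinct $r$-types.
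\end{proof}

\section{Smooth functions and centres}\label{sec:centres}

From now until the end of Section \ref{sec:proof}, the graph $\Gamma$ satisfies the hypotheses of Theorem \ref{thm:main}, and $p=p_\Gamma(Cn)\le n/C$. We assume that $C\ge10^5$. Finitely many further lower bounds on $C$, each depending only on $K$, will be imposed along the way.

Since there are only finitely many $n$-types, $V=\max_x|B(x,n)|$ is finite. Let $\mu$ be counting measure divided by $V$. Norms and inner products are taken in the real Hilbert space $L^2(\Gamma,\mu)$. The ball $B(x,(j+1)n)$ is the $n$-neighbourhood of $B(x,jn)$, so by induction every ball of radius $jn$ is covered by $K^{j-1}$ balls of radius $n$. By Lemma \ref{lem:dense}, every ball of radius $2n$ contains a ball of radius $n$ and size $V$. Hence
\begin{equation}\label{eq:volume}
\mu(B(x,jn))\le K^{j-1}\qquad\text{and}\qquad\mu(B(x,2n))\ge1
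\end{equation}
for all $x\in\Gamma$ and $j\in\N$.

Define
\[
\psi_y(x)=\left(1-\frac{d(x,y)}{4n}\right)_+\qquad\text{and}\qquad Tf(x)=\langle f,\psi_x\rangle.
\]
Call a function \emph{$A$-smooth near $x$} if it has the form $Tf$, with $f$ supported in $B(x,40n)$ and $\|f\|\le A$.

\begin{lemma}\label{lem:smooth}
A function that is $A$-smooth near $x$ is $O(A/n)$-Lipschitz. For each $\eta>0$, the set of all such functions is covered by $O_{A,\eta}(1)$ sets of diameter at most $\eta$.
\end{lemma}
\begin{proof}
If $y$ and $y'$ are adjacent then $\|\psi_y-\psi_{y'}\|\ll1/n$ by \eqref{eq:volume}, which gives the first claim. Also by \eqref{eq:volume}, the restriction of $T$ to $L^2(B(x,40n))$ has Hilbert--Schmidt norm $O(1)$. It therefore has $O_{A,\eta}(1)$ singular values greater than $\eta/4A$. So the set in question lies within $\eta/4$ of a ball of radius $O(A)$ in a subspace of dimension $O_{A,\eta}(1)$, which gives the second claim.
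\end{proof}

The function $T\psi_y$ is non-negative and supported in $B(y,8n)$. It is at least $1/16$ on $B(y,2n)$. Indeed, if $d(x,y)\le2n$ then $\psi_x$ and $\psi_y$ are both at least $1/4$ on the ball of radius $2n$ about a vertex within distance $n$ of both $x$ and $y$. In particular $\|T\psi_y\|\ge1/16$. Set
\[
\phi_y=\frac{T\psi_y}{\|T\psi_y\|}.
\]

For $v$ in the closed unit ball of $L^2(\Gamma,\mu)$, write $t_v(y)=(\langle v,\phi_y\rangle-\frac34)_+$, and let $E(v)$ be the support of $t_v$. If $d(y,y')>16n$ then $\phi_y$ and $\phi_{y'}$ are orthonormal. Since $2\cdot(3/4)^2>1$, Bessel's inequality shows that
\begin{equation}\label{eq:active}
E(v)\text{ has diameter at most }16n.
\end{equation}
In particular $E(v)$ is finite and $\mu(E(v))\ll1$. Define a number, a vector and an operator by
\[
F(v)=\int t_v(y)^3\,d\mu(y),\qquad D(v)=3\int t_v(y)^2\phi_y\,d\mu(y),\qquad H_vw=6\int t_v(y)\langle w,\phi_y\rangle\phi_y\,d\mu(y).
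\]
The function $F$ is convex. Along any segment in the unit ball, its first two derivatives are given by $D$ and $H$; only the finitely many $y\in E(u)\cup E(v)$ contribute on the segment from $u$ to $v$. The operator $H_v$ is positive, has finite rank and has trace $O(1)$. Since $|t_u-t_v|\le\|u-v\|$ pointwise, the Hilbert--Schmidt norm satisfies
\begin{equation}\label{eq:H.lip}
\|H_u-H_v\|_{\mathrm{HS}}\ll\|u-v\|.
\end{equation}

\begin{lemma}\label{lem:max}
The function $F$ attains its maximum on the unit ball. If $v$ is a maximiser then $\|v\|=1$ and $D(v)=\lambda v$ for some $\lambda\gg1$.
\end{lemma}
\begin{proof}
Restricting $v$ to the $8n$-neighbourhood of $E(v)$ does not decrease $F(v)$. By \eqref{eq:active} it therefore suffices to maximise over functions supported in some ball $B(x,24n)$. For each $x$ this is a compact problem whose value depends only on the $100n$-type of $x$. There are finitely many such types, so the maximum is attained.

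Fix $x$. The functions $\phi_y$ with $y\in B(x,2n)$ are $O(1)$-smooth near $x$. By Lemma \ref{lem:smooth} and \eqref{eq:volume}, there is a set $Y$ with $\mu(Y)\gg1$ such that $\|\phi_y-\phi_{y'}\|\le1/2$, and hence $\langle\phi_y,\phi_{y'}\rangle\ge7/8$, for all $y,y'\in Y$. Thus $F(\phi_y)\gg1$ for $y\in Y$.

Now let $v$ be a maximiser. Then $\langle D(v),v\rangle\ge3F(v)\gg1$. For $u=D(v)/\|D(v)\|$, convexity gives
\[
F(v)\ge F(u)\ge F(v)+\|D(v)\|-\langle D(v),v\rangle.
\]
This forces $v=u$, and then $\lambda=\langle D(v),v\rangle\gg1$.
\end{proof}

Fix a maximiser $v_0$, and let $\lambda$ be the corresponding number. The operator $H_{v_0}$ has $O(1)$ eigenvalues greater than $\lambda/8$, so there is an open interval $I\subset(\lambda/8,\lambda/4)$ of length $|I|\gg1$ containing none of them. We call $v$ a \emph{centre} if $v$ maximises $F$, satisfies $D(v)=\lambda v$ for this value of $\lambda$, and is such that $H_v$ has no eigenvalue in $I$. For a centre $v$, let $P_v$ be the orthogonal projection onto the sum of the eigenspaces of $H_v$ whose eigenvalues lie to the right of $I$.

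A centre $v$ is a linear combination, with positive coefficients, of the $\phi_y$ with $y\in E(v)$. It is therefore non-negative, it is positive on $B(y,2n)$ for each $y\in E(v)$, and its support lies in the $8n$-neighbourhood of $E(v)$. In particular its support has diameter at most $32n$. Every element of $\ran P_v$ vanishes outside the support of $v$.

The point of the equation $D(v)=\lambda v$ is that it makes differences between nearby centres visible to $P_v$, however small those differences are.

\begin{lemma}\label{lem:centres}
Any two centres $u,v$ satisfy $\|P_u-P_v\|\ll\|u-v\|$. Moreover, there exists $\eta_0\in(0,1/2]$ depending only on $K$ such that, if $u,u',v$ are centres with $\|u-v\|\le\eta_0$ and $\|u'-v\|\le\eta_0$, then
\[
\|P_u-P_v\|\le\tfrac12\qquad\text{and}\qquad\|u-u'\|\le2\|P_v(u-u')\|.
\]
\end{lemma}
\begin{proof}
Let $a$ be an eigenvector of $H_u$ with eigenvalue to the right of $I$, and let $b$ be an eigenvector of $H_v$ with eigenvalue to the left of $I$. Then $|I|\,|\langle a,b\rangle|\le|\langle(H_u-H_v)a,b\rangle|$. Summing the squares over orthonormal eigenbases and using \eqref{eq:H.lip} gives $\|(1-P_v)P_u\|\ll\|u-v\|$. The same holds with $u$ and $v$ exchanged. Since $P_u-P_v=(1-P_v)P_u-P_v(1-P_u)$, both claims about $P_u-P_v$ follow.

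Next, by \eqref{eq:H.lip},
\[
\lambda(u-u')=D(u)-D(u')=\int_0^1H_{u'+t(u-u')}(u-u')\,dt=H_v(u-u')+O(\eta_0\|u-u'\|).
\]
We have $\|(1-P_v)H_v\|\le\lambda/4$. Applying $1-P_v$ therefore gives $\|(1-P_v)(u-u')\|\le\frac12\|u-u'\|$ when $\eta_0$ is small enough, and this implies the last claim.
\end{proof}

For a centre $v$, let $U_v$ be the set consisting of $v$ and the unit ball of $\ran P_v$. For a vertex $x$, set
\[
W_x=\bigcup\{U_v:v\text{ is a centre with }v(x)>0\}.
\]
If $g$ is a local symmetry and $w$ is a function supported in its domain, write $gw$ for $w\circ g^{-1}$, extended by zero. This operation is linear and preserves inner products.

\begin{lemma}\label{lem:W}
Let $x\in\Gamma$.
\begin{enumerate}[label=(\roman*)]
\item\label{w:smooth} Every element of $W_x$ is supported in $B(x,32n)$, and is $O(1)$-smooth near every vertex of $B(x,n)$.
\item\label{w:equiv} Let $g$ have radius $100n$ at $x$, and let $v$ be a centre with $v(x)>0$. Then $gv$ is a centre and $g(\ran P_v)=\ran P_{gv}$. In particular, $g$ maps $W_x$ bijectively onto $W_{gx}$.
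\item\label{w:exists} There is a centre $v$ with $v(x)>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $v$ be a centre with $v(x)>0$. We have $v=D(v)/\lambda$, and every other element of $U_v$ has the form $H_vw'$ with $\|w'\|\le8/\lambda$. So each element of $U_v$ can be written as $\int_{E(v)}c(y)\phi_y\,d\mu(y)$ with $|c|\ll1$. Since $E(v)\subset B(x,24n)$, this gives \ref{w:smooth}.

The function $\phi_y$ is defined in terms of $V$ and the rooted graph $B(y,8n)$. If $g$ is as in \ref{w:equiv}, it follows that $g\phi_y=\phi_{gy}$ for every $y\in B(x,40n)$. These are the only $y$ for which $\langle v,\phi_y\rangle$ can be non-zero, and similarly for $gv$. Thus $F(gv)=F(v)$, $D(gv)=gD(v)$, and $g$ carries the non-zero eigenspaces of $H_v$ to those of $H_{gv}$. Applying this also to $g^{-1}$ gives \ref{w:equiv}.

Finally, pick $y\in E(v_0)$. By Lemma \ref{lem:dense} there is a local symmetry $g$ of radius $100n$ at $y$ with $d(gy,x)\le n$. The centre $gv_0$ is positive at $x$.
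\end{proof}

\section{A norm on local symmetries}\label{sec:norm}

For a local symmetry $g$ of radius $100n$ at $x$, define
\[
\|g\|_x=\sup_{w\in W_x}\|gw-w\|.
\]
If $\|g\|_x<1$ and $v$ is a centre positive at $x$, then the supports of $v$ and $gv$ meet. Hence
\begin{equation}\label{eq:displacement}
\|g\|_x<1\quad\Longrightarrow\quad d(x,gx)\le64n.
\end{equation}
Since local symmetries act isometrically on functions, we have
\[
\|gh\|_x\le\|g\|_x+\|h\|_x,\qquad\|g^{-1}\|_x=\|g\|_x,\qquad\|h^{-1}g\|_x=\sup_{w\in W_x}\|gw-hw\|
\]
whenever the maps involved have radius $100n$ at $x$. If $k$ fixes $x$ then it permutes $W_x$, so that $\|k^{-1}gk\|_x=\|g\|_x$. Below, the radii are always large enough for short products and their inverses to be defined by Lemma \ref{lem:product}. We comment on this only where a product has an unbounded number of factors.

\begin{lemma}\label{lem:pigeon}
For each $\eta>0$ there exists $M=M(K,\eta)\in\N$ such that the following holds. In any list of $M$ local symmetries of radius $1000n$ at $x$, each moving $x$ a distance at most $n$, there are two entries $g,h$ with $\|h^{-1}g\|_x\le\eta$.
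\end{lemma}
\begin{proof}
By Lemma \ref{lem:W}, the sets $W_x$ and $gW_x$ consist of functions that are $O(1)$-smooth near $x$. Use Lemma \ref{lem:smooth} to partition these functions into $O_\eta(1)$ cells of diameter at most $\eta/3$, and choose one element of $W_x$ from each cell that meets $W_x$. If $M$ is large enough, two entries $g,h$ send each chosen element into a common cell. As $g$ and $h$ are isometries on $W_x$, it follows that $\|gw-hw\|\le\eta$ for every $w\in W_x$.
\end{proof}

We now show that $\|\cdot\|_x$ has two properties of the distance to the identity in a Lie group: commutators of small elements are much smaller, and there are no small subgroups.

\begin{prop}\label{prop:gleason}
There exist $\eta_1\in(0,\eta_0/2]$ and $L\ge1$, depending only on $K$, such that the following hold for local symmetries $g,h,g_0,g_1,\ldots$ that have radius $1000n$ and norm at most $\eta_1$ at $x$.
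\begin{enumerate}[label=(\roman*)]
\item\label{g:comm} We have $\|g^{-1}h^{-1}gh\|_x\le L\|g\|_x\|h\|_x$.
\item\label{g:nss} If $g_0=1$ and $g_{j+1}$ agrees with $g_jg$ on $W_x$ for every $j\ge0$, then $\|g\|_x=0$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix a centre $v$ positive at $x$, and write $P=P_v$. Let $\delta(g)=\sup_{w\in U_v}\|gw-w\|$. Let $Z(g)$ be the map $w\mapsto P(gw-w)$ on $U_v$, and give such maps the supremum norm. It suffices to prove the two conclusions with $\delta$ in place of $\|\cdot\|_x$.

Let $a,b$ be local symmetries that have radius $500n$ and norm at most $\eta_0$ at $x$. For $w\in U_v$ and a unit vector $z\in\ran P$, we have $\langle(a-1)(b-1)w,z\rangle=\langle(b-1)w,(a^{-1}-1)z\rangle$. Therefore
\begin{equation}\label{eq:Z.add}
\|Z(ab)-Z(a)-Z(b)\|\le\delta(a)\delta(b).
\end{equation}

We claim also that
\begin{equation}\label{eq:Z.inj}
\delta(b^{-1}a)\ll\|Z(a)-Z(b)\|.
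\end{equation}
Write $\zeta=\|Z(a)-Z(b)\|$. Lemma \ref{lem:centres} gives $\|av-bv\|\le2\zeta$. Let $w$ lie in the unit ball of $\ran P$, and put $z=aw-bw$. Since $aw\in\ran P_{av}$ and $bw\in\ran P_{bv}$, the same lemma gives
\[
\|(1-P_{bv})z\|=\|(P_{av}-P_{bv})aw\|\ll\zeta
\qquad\text{and}\qquad
\|P_{bv}z\|\le\|Pz\|+\tfrac12\|z\|\le\zeta+\tfrac12\|z\|.
\]
Hence $\|z\|\ll\zeta$, which proves \eqref{eq:Z.inj}.

By \eqref{eq:Z.add} we have $\|Z(gh)-Z(hg)\|\le2\delta(g)\delta(h)$. Applying \eqref{eq:Z.inj} with $a=gh$ and $b=hg$ proves \ref{g:comm}.

In the situation of \ref{g:nss}, \eqref{eq:Z.add} and induction give $\|Z(g_j)-jZ(g)\|\le j\eta_1\delta(g)$. The maps $Z(g_j)$ are uniformly bounded, so letting $j\to\infty$ gives $\|Z(g)\|\le\eta_1\delta(g)$. On the other hand, \eqref{eq:Z.inj} with $b=1$ gives $\delta(g)\ll\|Z(g)\|$. If $\eta_1$ is small enough, these force $\delta(g)=0$.
\end{proof}

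\begin{lemma}\label{lem:spread}
Let $u,v$ be centres with $\|u-v\|\le\eta_0$, and let $g$ be a local symmetry of radius $200n$ at some point of the support of $v$. If $g$ fixes every element of $U_v$, then it fixes every element of $U_u$.
\end{lemma}
\begin{proof}
The supports of $u$ and $v$ meet, so Lemma \ref{lem:W} shows that $gu$ is a centre. It satisfies $\|gu-v\|=\|u-v\|$. Since $g$ preserves inner products and fixes $\ran P_v$ pointwise, we have $P_v(gw-w)=0$ for every $w\in U_u$. Taking $w=u$, Lemma \ref{lem:centres} gives $gu=u$.

It follows that $g$ preserves $\ran P_u$. So if $w\in\ran P_u$ then $gw-w$ lies in $\ran P_u\cap\ker P_v$, and this intersection is zero because $\|P_u-P_v\|\le1/2$.
\end{proof}

\section{Rigidity of local symmetries}\label{sec:rigid}

A local symmetry that barely moves $x$ need not have small norm, as the example of a rotation shows. Nevertheless, one can travel to almost anywhere in steps of small norm. The argument is the pigeonhole argument familiar from the Margulis lemma.

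\begin{lemma}\label{lem:travel}
Let $\eta\in(0,1)$, and suppose that $C$ is large enough in terms of $K$ and $\eta$. Let $x,z\in\Gamma$ satisfy $d(x,z)\le32n$. Then there are local symmetries $1=h_0,h_1,\ldots,h_m$ of radius $Cn/2$ at $x$ such that $d(h_mx,z)\le\eta n$ and, for $1\le i\le m$,
\[
d(x,h_ix)\le33n\qquad\text{and}\qquad\|h_{i-1}^{-1}h_i\|_x\le\eta.
\]
\end{lemma}
\begin{proof}
Let $M=M(K,\eta)$ be as in Lemma \ref{lem:pigeon}. Take $C\ge10M/\eta$, so that $10Mp\le\eta n$. Let $x=x_0,\ldots,x_m=z$ be a geodesic. By Lemma \ref{lem:dense} there are local symmetries $g_i$ of radius $Cn-p$ at $x$ with $d(g_ix,x_i)<p$, and we may take $g_0=1$. Each $s_i=g_{i-1}^{-1}g_i$ has radius $Cn-3p$ at $x$ and moves $x$ by at most $2p$. Thus a product of at most $M$ of the $s_i$, or the inverse of such a product, moves $x$ by at most $2Mp$ and has radius $(C-1)n$ at $x$.

We define $t_0,\ldots,t_m$ inductively, each as a product of fewer than $M$ of the $s_j$, starting with the empty product $t_0=1$. If $t_{i-1}s_i$ has fewer than $M$ factors, put $t_i=t_{i-1}s_i$. Otherwise it has exactly $M$ factors. Applying Lemma \ref{lem:pigeon} to the inverses of its $M$ non-empty initial subproducts, we can write $t_{i-1}s_i=abc$, where $b$ is a non-empty subproduct and $\|aba^{-1}\|_x\le\eta$. In this case put $t_i=ac$.

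Now set $h_i=g_it_i^{-1}$. Then $h_{i-1}^{-1}h_i=t_{i-1}s_it_i^{-1}$ is either $1$ or $aba^{-1}$, and $d(h_ix,x_i)\le(2M+1)p\le\eta n$.
\end{proof}

\begin{prop}[unique continuation]\label{prop:uc}
Let $g,h$ be local symmetries of radius $2000n$ at $x$ that agree on $W_x$. Then they agree on $W_{x'}$ for every neighbour $x'$ of $x$.
\end{prop}
\begin{proof}
The vertices $gx$ and $hx$ lie in the support of a common centre, so $f=h^{-1}g$ has radius $1000n$ at $x$. It fixes every element of $W_x$.

Let $v$ be a centre positive at $x'$, and choose $y\in E(v)$ with $d(y,x')\le8n$. Apply Lemma \ref{lem:travel} with $\eta=\eta_0$ to travel from $y$ towards $x$, and put $u_i=h_iv$. These are centres, and $\|u_i-u_{i-1}\|\le\eta_0$ because $v\in W_y$. The centre $u_i$ is positive on $B(h_iy,2n)$, and $h_iy\in B(x,42n)$.

In particular $u_m(x)>0$, so $f$ fixes every element of $U_{u_m}$. Applying Lemma \ref{lem:spread} to $u_{m-1},\ldots,u_0=v$ in turn shows that $f$ fixes every element of $U_v$.
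\end{proof}

The second rigidity statement is proved by the method of shrinking commutators that goes back to Bieberbach and Frobenius. Write $R_0=10^4n$.

\begin{prop}[bounded stabilisers]\label{prop:stab}
The local symmetries of radius $R_0$ at $x$ that fix $x$ induce only $O(1)$ distinct permutations of $W_x$.
\end{prop}
\begin{proof}
Put $\eta_2=\min(\eta_1/3,1/(2L))$. By Lemma \ref{lem:pigeon}, it suffices to show that if $k$ has radius $R_0$ at $x$, fixes $x$, and satisfies $\|k\|_x\le\eta_2$, then $\|k\|_x=0$. Note that $k$ permutes $B(x,R_0)$, so all of its powers have radius $R_0$. We write $a^k=k^{-1}ak$.

\smallskip
\emph{Step 1. If $u$ has radius $R_0$ at $x$ and $\|u\|_x\le\eta_2$, then $ku$ and $uk$ agree on $W_x$.}

Define $u_0=u$ and $u_{i+1}=u_i^{-1}u_i^k$. We regard these as words in the letters $(u^{k^j})^{\pm1}$, each of which has radius $R_0-64n$ at $x$. We claim that
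\begin{enumerate}[label=(\alph*)]
\item every terminal subword of $u_i$ or of $u_i^{-1}$ has radius $R_0-128n$ and norm at most $(3-2^{1-i})\eta_2$ at $x$; and
\item $\|u_i\|_x\le2^{-i}\eta_2$.
\end{enumerate}
This is clear for $i=0$. Suppose it holds for $i$, and note that conjugation by $k$ preserves both properties. A terminal subword of $u_{i+1}$ is either a terminal subword of $u_i^k$, or has the form $wu_i^k$ with $w$ a terminal subword of $u_i^{-1}$. In either case it has radius $100n$ and norm at most $(3-2^{1-i})\eta_2+2^{-i}\eta_2=(3-2^{-i})\eta_2$. The same argument applies to $u_{i+1}^{-1}$. By \eqref{eq:displacement} all of these subwords move $x$ by at most $64n$, so Lemma \ref{lem:product} shows that they have radius $R_0-128n$. This gives (a) for $i+1$. Proposition \ref{prop:gleason}\ref{g:comm} gives $\|u_{i+1}\|_x\le L\eta_2\|u_i\|_x\le\frac12\|u_i\|_x$, which is (b).

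Since $\Gamma$ is locally finite, the maps $u_i$ have only finitely many distinct restrictions to $B(x,100n)$. By (b), therefore, $\|u_i\|_x=0$ for all large $i$.

Suppose that $i\ge1$ and $\|u_{i+1}\|_x=0$. Write $a=u_{i-1}$ and $c=u_i=a^{-1}a^k$. Then $c^k$ agrees with $c$ on $W_x$, and since $k$ permutes $W_x$, so does $c^{k^j}$ for every $j\ge0$. The maps $g_j=a^{-1}a^{k^j}$ have norm at most $2\eta_2$, and $g_{j+1}=g_jc^{k^j}$ agrees with $g_jc$ on $W_x$. Proposition \ref{prop:gleason}\ref{g:nss} gives $\|u_i\|_x=0$. By downward induction $\|u_1\|_x=0$, which completes Step 1.

\smallskip
\emph{Step 2. Every power of $k$ has norm at most $\eta_1$.}

Let $\eta\le\eta_2$ be a small constant depending only on $K$. Given $z\in B(x,32n)$, take $h_0,\ldots,h_m$ from Lemma \ref{lem:travel}. We show by induction that $kh_i$ and $h_ik$ agree on $W_x$. If $kh_{i-1}$ and $h_{i-1}k$ agree on $W_x$, then by Proposition \ref{prop:uc} they agree on $W_y$ for every $y\in B(x,64n)$. Put $u=h_{i-1}^{-1}h_i$. For $w\in W_x$ we have $uw\in W_{ux}$, so \eqref{eq:displacement} and Step 1 give
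\[
kh_iw=kh_{i-1}uw=h_{i-1}kuw=h_{i-1}ukw=h_ikw.
\]

Write $h=h_m$, and let $j\ge0$. The maps $k^jh$ and $hk^j$ agree on $W_x$, and hence on $W_{h^{-1}x}$ by Proposition \ref{prop:uc}. Let $w\in W_x$ and put $w'=h^{-1}w\in W_{h^{-1}x}$. Then $k^jw=hk^jw'$. Since $k$ fixes $x$, it follows that
\[
(k^jw)(hx)=(k^jw')(x)=w'(x)=w(hx).
\]
Thus the function $k^jw-w$ has a zero within distance $\eta n$ of every $z\in B(x,32n)$. By Lemmas \ref{lem:smooth} and \ref{lem:W}, this function is supported in $B(x,32n)$ and is $O(1/n)$-Lipschitz. Its norm is therefore $O(\eta)$, by \eqref{eq:volume}. Taking $\eta$ small enough completes Step 2.

\smallskip
Proposition \ref{prop:gleason}\ref{g:nss}, applied with $g=k$ and $g_j=k^j$, now gives $\|k\|_x=0$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

We begin by finding a radius at which local symmetries can be enlarged. This is what allows them to be continued along arbitrarily long paths.

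\begin{lemma}\label{lem:singer}
There is an integer $R\in[R_0,R_0+n]$ with the following property. For every vertex $x$ and every local symmetry $g$ of radius $R$ at $x$, there is a local symmetry of radius $R+1$ at $x$ that sends $x$ to $gx$ and agrees with $g$ on $W_x$.
\end{lemma}
\begin{proof}
For $R_0\le r\le Cn$, let $Q_r(x)$ be the group of permutations of $W_x$ induced by the local symmetries of radius $r$ at $x$ that fix $x$. These groups decrease as $r$ increases. Their orders are $O(1)$ by Proposition \ref{prop:stab}, and depend only on $r$ and the $Cn$-type of $x$.

Let $x_1,\ldots,x_p$ represent the $Cn$-types. The integer $p_\Gamma(r)-\sum_i|Q_r(x_i)|$ is a non-decreasing function of $r$, and takes $O(p)$ values. If $C$ is large enough, it therefore takes the same value at $R$ and $R+1$ for some $R\in[R_0,R_0+n]$. Then $p_\Gamma(R+1)=p_\Gamma(R)$, and $Q_{R+1}(x)=Q_R(x)$ for every $x$.

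Now let $g$ have radius $R$ at $x$. The vertices $x$ and $gx$ have the same $R$-type, and hence the same $(R+1)$-type. So there is a local symmetry $h$ of radius $R+1$ at $x$ with $hx=gx$. The map $h^{-1}g$ agrees on $W_x$ with some $k$ of radius $R+1$ fixing $x$, and $hk$ is as required.
\end{proof}

Fix such an $R$. Write $x\approx y$ if some local symmetry of radius $R$ at $x$ sends $x$ to $y$ and fixes every element of $W_x$. In that case $W_y=W_x$, and it follows that $\approx$ is an equivalence relation. Write $\bar x$ for the class of $x$, and $\bG$ for the quotient graph. Equivalent vertices lie in the support of a common centre, so every class has diameter at most $32n$. In particular, $\bG$ is locally finite.

\begin{lemma}\label{lem:lift}
Every path in $\bG$ starting at $\bar x$ is the image of a path of the same length in $\Gamma$ starting at $x$.
\end{lemma}
\begin{proof}
It suffices to treat one edge. Suppose that $x'\approx x$ and that $y'$ is a neighbour of $x'$. By Lemma \ref{lem:singer}, some $g$ of radius $R+1$ at $x'$ sends $x'$ to $x$ and fixes every element of $W_{x'}$. It has radius $R$ at $y'$, and fixes every element of $W_{y'}$ by Proposition \ref{prop:uc}. Thus $gy'$ is a neighbour of $x$ with $gy'\approx y'$.
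\end{proof}

A \emph{germ} at $\bar x$ is the map on $W_x$ induced by a local symmetry $g$ of radius $R$ at $x$, and its \emph{target} is $\overline{gx}$. If $g$ and $h$ induce the same germ then $hg^{-1}$ shows that $gx\approx hx$, so the target is well defined. Composing with a map that witnesses $x'\approx x$ shows that the germs and their targets do not depend on the representative $x$. We regard the source $\bar x$ as part of the data of a germ. Germs can be inverted, and can be composed when the target of one is the source of the other. A germ from $\bar x$ to itself is induced by a local symmetry fixing $x$, so by Proposition \ref{prop:stab} there are $O(1)$ such germs.

Let $\gamma$ be a germ at $\bar x$, and let $\bar y$ be a neighbour of $\bar x$ in $\bG$. Choose adjacent representatives $x,y$, and use Lemma \ref{lem:singer} to choose $g$ of radius $R+1$ at $x$ inducing $\gamma$. We call the germ induced by $g$ at $\bar y$ the \emph{continuation} of $\gamma$.

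This does not depend on the choices. Indeed, if $x',y',g'$ are other choices then $g'$ has radius $R-32n$ at $x$ and agrees with $g$ on $W_x$, so it agrees with $g$ on $W_y=W_{y'}$ by Proposition \ref{prop:uc}. Furthermore, the targets $\overline{gx}$ and $\overline{gy}$ are adjacent: they are joined by the edge from $gx$ to $gy$, and they are distinct because, if $t$ witnessed $gx\approx gy$, then $g^{-1}tg$ would witness $x\approx y$.

Given a path $\beta$ in $\bG$ starting at $\bar x$, we may continue $\gamma$ along $\beta$ one edge at a time. Write $\gamma^\beta$ for the final germ, and $\gamma(\beta)$ for the path traced out by the targets. Identity germs continue to identity germs, and
\begin{equation}\label{eq:functor}
(\gamma'\gamma)(\beta)=\gamma'(\gamma(\beta)),\qquad(\gamma'\gamma)^\beta=(\gamma')^{\gamma(\beta)}\gamma^\beta
\end{equation}
whenever $\gamma'\gamma$ is defined. For a single edge this follows by composing representatives of radius $R+1$, and in general it follows by induction.

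\begin{lemma}\label{lem:monodromy}
Let $\gamma$ be a germ at $\bar x$, induced by a local symmetry $g$ of radius $\max(R,\ell+2000n)$ at $x$. Then $\gamma^\beta=\gamma$ for every closed path $\beta$ at $\bar x$ of length at most $\ell$. In particular, $\gamma(\beta)$ is closed.
\end{lemma}
\begin{proof}
Lift $\beta$ to a path $x=x_0,\ldots,x_m$ in $\Gamma$. The map $g$ has radius $2000n$ at every $x_i$. By Proposition \ref{prop:uc} and induction, the continuation of $\gamma$ to $\bar x_i$ is the restriction of $g$ to $W_{x_i}$. Finally, $W_{x_m}=W_x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first construct a group. Let $\pi:\tG\to\bG$ be the regular covering corresponding to the normal subgroup of the fundamental group generated by the closed paths of length at most $100n$. Let $\widetilde\Lambda$ be its group of deck transformations. For $a\in\tG$ and a path $\beta$ starting at $\pi(a)$, write $a\cdot\beta$ for the endpoint of the lift of $\beta$ starting at $a$. Thus $a\cdot\beta=a\cdot\beta'$ if and only if $\beta'$ can be obtained from $\beta$ by inserting and deleting closed subpaths of length at most $100n$.

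Given $a,a'\in\tG$ and a germ $\gamma$ from $\pi(a)$ to $\pi(a')$, define $\theta=[a,a',\gamma]$ by
\[
\theta(a\cdot\beta)=a'\cdot\gamma(\beta).
\]
Lemma \ref{lem:monodromy} applies to every germ with $\ell=100n$. It shows that inserting a short closed subpath into $\beta$ inserts one of the same length into $\gamma(\beta)$, and changes nothing else. So $\theta$ is well defined. It sends edges to edges, and by \eqref{eq:functor} it has inverse $[a',a,\gamma^{-1}]$. Hence $\theta\in\Aut(\tG)$.

For every path $\beta$ from $\pi(a)$ we have
\begin{equation}\label{eq:rebase}
[a,a',\gamma]=[a\cdot\beta,\;a'\cdot\gamma(\beta),\;\gamma^\beta],
\end{equation}
so the first entry of $\theta$ can be taken to be any vertex. By \eqref{eq:functor} we have $[a',a'',\gamma'][a,a',\gamma]=[a,a'',\gamma'\gamma]$. These automorphisms therefore form a group $\widetilde G$.

The elements of $\widetilde G$ given by identity germs are exactly the deck transformations, so $\widetilde\Lambda<\widetilde G$. The stabiliser of $a$ consists of the elements $[a,a,\gamma]$, and so has order $O(1)$. If $x,y\in\Gamma$ have the same $R$-type then all the vertices above $\bar x$ and $\bar y$ lie in one orbit, so $\widetilde G$ has at most $p$ orbits. Since $\tG$ is connected, every orbit comes within distance $p$ of every vertex.

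\smallskip
Next we find an approximate group in $\widetilde G$. Fix $o\in\tG$, write $A_r=\{\theta\in\widetilde G:d(o,\theta o)\le r\}$, and put $S=A_{3p}$. This is a finite symmetric set containing the identity. Approximating every $p$th vertex of a geodesic by a point of the orbit of $o$ shows that
\begin{equation}\label{eq:word}
A_{jp}\subset S^j\subset A_{3jp}\qquad(j\in\N).
\end{equation}
In particular, $S$ generates $\widetilde G$. Let $m=\lceil2n/p\rceil$, so that $m\ge2C$ and $2n\le mp\le3n$.

By Lemma \ref{lem:lift}, the ball of radius $18n$ about $\pi(o)$ is covered by $K^{17}$ sets of diameter at most $2n$. Two vertices of $B(o,18n)$ that project into the same set are at distance at most $2n$ in $\tG$, since closed paths of length at most $38n$ lift to closed paths. Hence $A_{18n}$ is covered by $K^{17}$ left translates of $A_{2n}$. By \eqref{eq:word},
\begin{equation}\label{eq:approx}
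S^m\text{ is a }K^{17}\text{-approximate group.}
\end{equation}
If $C$ is large enough, Theorem \ref{thm:bgt} now gives a normal subgroup $H\subset S^{4m}\subset A_{36n}$ such that $\widetilde G/H$ has a nilpotent normal subgroup of rank, step and index $O(1)$.

Put $\Delta=\tG/H$, and let $G$ and $\Lambda$ be the images of $\widetilde G$ and $\widetilde\Lambda$ in $\Aut(\Delta)$. Conclusion \ref{m:nilp} is immediate. Each vertex stabiliser in $G$ is the image of a vertex stabiliser in $\widetilde G$, which gives \ref{m:orbits}. Let $\sigma$ be the partition of $\Gamma$ into fibres of the map
\[
\Gamma\longrightarrow\bG=\tG/\widetilde\Lambda\longrightarrow\tG/\widetilde\Lambda H=\Delta/\Lambda,
\]
so that \ref{m:iso} holds.

Since $H$ is normal, its elements move every point of the orbit of $o$ by at most $36n$, and hence every vertex of $\tG$ by at most $38n$. So if $x,y$ lie in one block of $\sigma$ then $d(\bar x,\bar y)\le38n$. By Lemma \ref{lem:lift} we get $d(x,y)\le38n+32n$, which is \ref{m:diam}. Paths in $\Delta/\Lambda$ lift to $\tG$, and hence to $\bG$ and to $\Gamma$, with any prescribed starting point. Together with \ref{m:diam} this gives \ref{m:qi}.

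\smallskip
It remains to prove \ref{m:normal}. The group $\widetilde G$ is finitely generated and is virtually nilpotent modulo a finite normal subgroup. It therefore satisfies the ascending chain condition on subgroups, and in particular $\widetilde\Lambda$ is finitely generated. Choose $\ell$ such that $\widetilde\Lambda$ is generated by elements $\lambda=[o,o\cdot\beta,1]$ with $\beta$ a closed path of length at most $\ell$. Choose $e\in\Gamma$ with $\bar e=\pi(o)$, and let $X$ be the set of vertices with the same $(R+\ell)$-type as $e$.

Let $x\in X$, and let $a\in\tG$ lie above $\bar x$. Take a local symmetry of radius $R+\ell$ at $e$ sending $e$ to $x$. Let $\gamma$ be its germ, and put $\theta=[o,a,\gamma]$. For each generator $\lambda$ as above, Lemma \ref{lem:monodromy} gives $\gamma^\beta=\gamma$. By \eqref{eq:rebase},
\[
\theta\lambda\theta^{-1}=[a,\;a\cdot\gamma(\beta),\;1]\in\widetilde\Lambda.
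\]
Thus $\theta\widetilde\Lambda\theta^{-1}\subset\widetilde\Lambda$. The groups $\theta^{-j}\widetilde\Lambda\theta^j$ form an ascending chain, so equality holds. We have shown that the orbit of $o$ under the normaliser $\widetilde N$ of $\widetilde\Lambda$ contains every vertex above the image of $X$ in $\bG$.

If $\Gamma$ is vertex transitive then $X=\Gamma$, and $\widetilde N$ is transitive. If $r-p_\Gamma(r)$ is unbounded above then, by Lemma \ref{lem:dense}, every vertex of $\Gamma$ is within a bounded distance of $X$. In that case $\widetilde N$ has finitely many orbits on $\tG$, and since stabilisers are finite it has finite index in $\widetilde G$. The image of $\widetilde N$ in $G$ normalises $\Lambda$, so \ref{m:normal} follows.
\end{proof}

\section{Growth of graphs with few types of ball}

In this section we prove Corollaries \ref{cor:doubling}, \ref{cor:one.ball} and \ref{cor:mh}.

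\begin{proof}[Proof of Corollary \ref{cor:doubling}]
If $r\le1000n$ then a ball of radius $2r$ is covered by $K^{2000}$ balls of radius $n$, so suppose that $r>1000n$. We keep the notation of the proof of Theorem \ref{thm:main}. By \eqref{eq:approx} we have $|S^{2m+1}|\le K^{34}|S^m|$, so Theorem \ref{thm:bt} applies if $C$ is large enough.

Put $j=\lfloor r/(24p)\rfloor\ge m$. By \eqref{eq:word} we have $A_{3r}\subset S^{100j}$ and $S^{2j}\subset A_{r/4}$. Take a maximal family of disjoint translates $\theta S^j$ with $\theta\in S^{100j}$. It has at most $|S^{101j}|/|S^j|\ll_K1$ members, and the corresponding sets $\theta S^{2j}$ cover $S^{100j}$. Hence $A_{3r}$ is covered by $O_K(1)$ left translates of $A_{r/4}$.

Every vertex of $\tG$ lies within distance $p$ of the orbit of $o$. It follows that every ball of radius $2r$ in $\tG$ is covered by $O_K(1)$ balls of radius $r/4+p$, and the same is then true in $\bG$. By Lemma \ref{lem:lift}, the preimage in $\Gamma$ of a ball of radius $r/4+p$ lies in a ball of radius $r/4+p+32n\le r$.
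\end{proof}

For the other two corollaries we need to pass from volumes to coverings. Write $V(s)=\sup_x|B(x,s)|$.

\begin{lemma}\label{lem:cover}
Let $\Gamma$ be a connected, locally finite graph, and let $s\in\N$ satisfy $p_\Gamma(2s)\le s$. Then $|B(x,2s)|\ge V(s)$ for every $x$. If in addition $V(10s)\le KV(s)$, then $\Gamma$ is $K$-doubling at scale $4s$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:dense}, every $s$-type occurs within distance $s$ of $x$, which gives the first claim. Now take a maximal subset of $B(x,8s)$ whose elements are at pairwise distance greater than $4s$. The balls of radius $2s$ about its elements are disjoint and lie in $B(x,10s)$, so there are at most $K$ of them. The balls of radius $4s$ about the same points cover $B(x,8s)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:one.ball}]
Throughout, $r$ is large in terms of $d$ and $\eps$. Put $s_i=10^i\lceil r^{1-2\eps/3}\rceil$ and $k=\lceil\frac\eps4\log_{10}r\rceil$. Then $s_k\le r^{1-\eps/3}$, and $p_\Gamma(2s_i)\le r^{1-\eps}\le s_i$ for every $i\le k$. By Lemma \ref{lem:cover}, $V(s_k)\le|B(e,r)|\le r^d$. So for some $i<k$ we have $V(10s_i)\le KV(s_i)$ with $K=10^{4d/\eps}$.

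By the same lemma, $\Gamma$ is $K$-doubling at scale $n=4s_i\le r^{1-\eps/3}$. With $C=C(K)$ as in Theorem \ref{thm:main}, we have $Cn\le r$ and $p_\Gamma(Cn)\le r^{1-\eps}\le n/C$. Theorem \ref{thm:main} and Corollary \ref{cor:doubling} therefore apply. Iterating the latter gives $|B(x,m)|\le m^{O_K(1)}V(n)$ for every $m\ge r$, and $V(n)\le r^d\le m^d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mh}]
We may assume that $d\ge0$. Put $K=10^{d+1}$, and let $C=C(K)$. For all large $s$ we have $p_\Gamma(2s)\le s$ and $p_\Gamma(4Cs)\le4s/C$.

Suppose that $V(10s)>KV(s)$ for all large $s$. Then $V(s)\gg_\Gamma s^{d+1}$, and Lemma \ref{lem:cover} gives $|B(e,r)|\gg_\Gamma r^{d+1}$ for all large $r$, contrary to hypothesis. By Lemma \ref{lem:cover}, therefore, the hypotheses of Theorem \ref{thm:main} hold with $n=4s$ for some $s$.

By conclusion \ref{m:normal}, the normaliser $N$ of $\Lambda$ has finite index in $G$. The finitely generated virtually nilpotent group $N/\Lambda$ then acts on $\Delta/\Lambda\cong\Gamma/\sigma$ with finite stabilisers and finitely many orbits. By the \v Svarc--Milnor lemma and conclusion \ref{m:qi}, the graph $\Gamma$ is quasi-isometric to $N/\Lambda$, and hence to a nilpotent subgroup of finite index in $N/\Lambda$.

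Finally, $\Gamma$ has bounded degree because $p_\Gamma(1)$ is finite, so it has the same order of growth as this nilpotent group. By the Bass--Guivarc'h formula \cite{bass,guivarch}, that order is $r^D$ for an integer $D$.
\end{proof}

\end{document}
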